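\documentclass[11pt]{amsart}
\usepackage{fullpage,parskip,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oO}{\overline{\mathcal{O}}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ip}{\mathfrak{i}^+}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\tr}{\mathrm{tr}}
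\newcommand{\Wa}{W_{\mathrm{aff}}}

\begin{document}
\title{Lusztig strata and the irregular Deligne--Simpson problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the possible monodromies of a $G$-connection on $\bP^1$ with one regular singularity and one singularity of an arbitrary prescribed irregular class. They form an open union of Lusztig strata. The strata that occur are detected by a character sum, which also handles any number of singular points. For an isoclinic class, they are the strata whose Weyl group representation occurs in the simple spherical module of the rational Cherednik algebra. We show that there is a unique minimal unipotent monodromy for every irregular class with one level, and that this fails for toral classes with two levels. The latter disproves a conjecture of Kamgarpour and Whitbread.
\end{abstract}

\maketitle

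\section{Introduction}

Let $G$ be an almost simple complex algebraic group. Given local data at finitely many points of $\bP^1$, the Deligne--Simpson problem asks whether some $G$-connection realises them. In type $A$, large parts of this problem have been settled in terms of quivers; see \cite{CBH, Shu, Hiroe}. For general $G$, the most complete results concern connections on $\bP^1-\{0,\infty\}$ with a regular singularity at $\infty$ and a given irregular class $A\neq 0$ at $0$. Let $\Omega_A\subseteq G$ be the set of monodromies of such connections. As in \cite{JY, KW}, the formal monodromy at $0$ is left free and reducible connections are allowed.

The class $A$ is called \emph{isoclinic} if its leading coefficient is regular semisimple. Completing work of Jakob and Yun \cite{JY}, Kamgarpour and Whitbread proved that if $A$ is isoclinic of slope $\nu$, then there is a unipotent class $\cC_\nu$ such that a unipotent class $\cC$ lies in $\Omega_A$ exactly when $\cC\geq \cC_\nu$ in the closure order \cite[Theorem 1]{KW}. They conjectured that such a minimal class exists for every toral $A$ \cite[\S 2.4]{KW}.

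In this paper, we allow both $A$ and $\cC$ to be arbitrary. Let $\ft$ be a Cartan subalgebra, $W$ the Weyl group, and $S=\bC[\ft]$. Lusztig \cite{LStrata} attached to each conjugacy class $\cC\subset G$ an irreducible $W$-submodule $E_\cC\subset S$, which is the Springer representation when $\cC$ is unipotent. The classes with a given $E_\cC$ form a \emph{stratum}. There are finitely many strata. Our first result is the following.

\begin{thm}\label{t:general}
Let $A$ be any non-zero irregular class.
\begin{enumerate}
\item The set $\Omega_A$ is open in $G$.
\item There is a $W$-stable graded ideal $I_A\subset S$ such that a conjugacy class $\cC$ lies in $\Omega_A$ if and only if $E_\cC\not\subset I_A$. In particular, $\Omega_A$ is a union of strata.
\item A conjugacy class $\cC$ lies in $\Omega_A$ if and only if
\[
\sum_{E\in\Irr(W)}\tr(\tau_A,E_q)\,\mathsf m_\cC(E)\neq 0,
\]
where $\tau_A$ is an element of the finite Hecke algebra and $\mathsf m_\cC(E)$ is a rational function of $q$, both given explicitly in \S\ref{ss:count}.
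\end{enumerate}
\end{thm}

We prove part (3) for any number of regular singularities and any positive number of irregular ones; see Theorem \ref{t:count}.

In the isoclinic case, the answer takes a simpler form. Let $L_\nu$ denote the simple quotient of the polynomial representation $S$ of the rational Cherednik algebra of $W$ with parameter $\nu$.

\begin{thm}\label{t:isoclinic}
Let $A$ be isoclinic of slope $\nu$ and let $\cC\subset G$ be any conjugacy class. Then $\cC\subset\Omega_A$ if and only if $E_\cC$ occurs in $L_\nu$.
\end{thm}

The closest earlier result is that of Jakob and Yun \cite[\S 1]{JY}, who prescribe the adjoint orbit of the residue instead of the monodromy. For elliptic slopes, they show that a connection exists exactly when a certain Springer representation occurs in $L_\nu$, and they reduce the other slopes to a Levi subgroup. Since a residue determines the monodromy only in the absence of resonance, this does not reach classes whose semisimple part has a connected centraliser that is not a Levi subgroup. In particular, it does not reach the strata containing no unipotent element. Our proof follows theirs in passing through affine Springer fibres, but it treats all slopes and classes together.

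Finally, we settle the conjecture. The \emph{levels} of $A$ are the pole orders of the non-zero functions $\alpha(A)$, where $\alpha$ runs over the roots. Thus, the isoclinic classes are the toral classes with one level.

\begin{thm}\label{t:nice}\leavevmode
\begin{enumerate}
\item Suppose $A$ has one level, but is not necessarily toral. Then there is a unipotent class $\cC_A$ such that a unipotent class $\cC$ lies in $\Omega_A$ if and only if $\cC\geq\cC_A$.
\item For each $N\geq 3$, the group $\SL_{2N}$ has a toral irregular class $A$ with two levels such that $\Omega_A$ contains exactly $\lfloor (N+1)/2\rfloor$ minimal unipotent classes. Hence the conjecture of \cite[\S 2.4]{KW} is false.
\end{enumerate}
\end{thm}

One half of the conjecture survives: by Theorem \ref{t:general}(1), the unipotent classes in $\Omega_A$ always form an upward closed set. We deduce Theorem \ref{t:nice}(1) from \cite[Theorem 1]{KW}. The proofs of our other theorems do not use that result, and involve no computer calculation.

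\subsection{Structure of the text}
In \S\ref{s:general}, we study the monodromy map on spaces of Stokes filtrations and prove Theorem \ref{t:general}. In \S\ref{s:isoclinic}, we relate $\Omega_A$ and $L_\nu$ to the same affine Springer fibre and prove Theorem \ref{t:isoclinic}. Theorem \ref{t:nice} is proved in \S\ref{s:nice}.

\section{Connections with arbitrary irregular class}\label{s:general}

Fix a maximal torus $T\subset G$ with Lie algebra $\ft$ and root system $\Phi$. Cohomology of complex varieties is taken with complex coefficients.

\subsection{Springer representations and strata}\label{ss:Springer}
Let $\cC$ be the class of an element with Jordan decomposition $su$, where $s\in T$. Let $G_s$ be the connected centraliser of $s$, with Weyl group $W_s\subseteq W$. Let $B_s\supset T$ be a Borel subgroup of $G_s$ and $\fn_s$ the nilradical of its Lie algebra. For a nilpotent $e\in\fg_s$, let $\fB_e\subseteq G_s/B_s$ be its Springer fibre. Write $\cO$ for the $G_s$-orbit of $\log u$, and put $d_\cC=\dim\fB_{\log u}$, so that $\dim\cC=|\Phi|-2d_\cC$.

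Let $E_u$ be the Springer representation of $W_s$ attached to $\cO$ and the trivial local system, normalised to be trivial when $\cO$ is regular. We need three standard facts.
\begin{enumerate}
\item[(S1)] The representation $E_u$ occurs in $S$ exactly once in degree $d_\cC$, and not in lower degree. We identify $E_u$ with this subspace of $S$.
\item[(S2)] For $e\in\oO$, the composite $S\to H^*(G_s/B_s)\to H^*(\fB_e)$ is injective on $E_u$.
\item[(S3)] Let $\Gm$ scale $\fn_s$ through a character. Every homogeneous element of the $E_u$-isotypic component of $S=H^*_{B_s}(\fn_s)$ lifts to a class in $H^*_{B_s\times\Gm}(\fn_s)$ which vanishes on $\fn_s-\oO$.
\end{enumerate}
For (S1), and for (S2) with $e\in\cO$, see \cite{BM} and \cite[\S\S 2.1--2.2]{LStrata}. The general case of (S2) follows because a class vanishing on one fibre of a proper map vanishes on nearby fibres. Fact (S3) holds because $H^*_{B_s\times\Gm}(\fn_s)$ is the equivariant cohomology of the Springer sheaf, it surjects $W_s$-equivariantly onto $S$, and the $E_u$-isotypic summand of the Springer sheaf is supported on $\oO$ \cite{BM}.

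By definition, $E_\cC$ is the span of the $W$-translates of $E_u$, that is, the truncated induction of $E_u$. It is irreducible, and it occurs in $S$ once in degree $d_\cC$ and not in lower degree \cite[\S\S 1.1, 2.1]{LStrata}. So the subspace $E_\cC$ is determined by its isomorphism class.

\subsection{Riemann--Hilbert correspondence}\label{ss:RH}
An irregular class is represented by an element $A\in t^{-1/m}\ft[t^{-1/m}]$ such that $A(e^{2\pi i}t)=\Ad(n)A(t)$ for some $n\in N_G(T)$. A connection has class $A$ if it is gauge equivalent over $\bC(\!(t^{1/m})\!)$ to $d+(A+O(1))\,dt/t$. Let $H\supseteq T$ be the Levi subgroup centralising the coefficients of $A$. The class is \emph{toral} if $H=T$. Fix a Borel subgroup $B_H\supseteq T$ of $H$. Multiplying $n$ by an element of $N_H(T)$, we may assume that it normalises $B_H$.

If $\alpha$ is not a root of $H$, let $a_\alpha t^{-\kappa_\alpha}$ be the leading term of $\alpha(A)$. We call $\kappa_\alpha$ the level of $\alpha$, and put
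\[
f_\alpha(\theta)=\mathrm{Re}(a_\alpha e^{-i\kappa_\alpha\theta}),\qquad\theta\in\mathbb R.
\]
The zeros of these functions are the Stokes directions. They cut $\mathbb R$ into consecutive open intervals $\Theta_i$, $i\in\bZ$, with $\Theta_{i+\ell}=\Theta_i+2\pi$ for some $\ell\geq1$. Let $P_i=HU_i$ be the parabolic subgroup whose unipotent radical $U_i$ has as roots those $\alpha$ with $f_\alpha<0$ on $\Theta_i$. Since $f_{n\alpha}(\theta+2\pi)=f_\alpha(\theta)$, we have $P_{i+\ell}=nP_in^{-1}$. Put $B_i=B_HU_i$, and take $B=B_0$ as the standard Borel subgroup of $G$.

Let $X_A$ be the variety of tuples $(g,Q_0,\dots,Q_\ell)$, where $g\in G$, each pair $(Q_{i-1},Q_i)$ of parabolic subgroups is conjugate to $(P_{i-1},P_i)$, and $Q_\ell=gQ_0g^{-1}$. As an iterated fibration in homogeneous spaces, it is smooth and irreducible. A point of $X_A$ above $g$ is the same as a Stokes filtration of class $A$ on a local system with local monodromy $g$. By \cite[Theorem 3.5.3]{HJ} (see also \cite{BY}), algebraic $G$-connections on a punctured curve are equivalent to $G$-local systems with a Stokes filtration at each puncture. Therefore, $\Omega_A$ is the image of $X_A\to G$.\footnote{Reversing the orientation replaces $g$ by $g^{-1}$. This is harmless, as our criteria are the same for $\cC$ and $\cC^{-1}$.}

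Define
\[
Z=P_0\times\dots\times P_\ell,\qquad \phi:Z\to G,\quad \phi(p)=p_0\cdots p_\ell\, n.
\]
There is a surjection $G\times Z\to X_A$, which sends $(h,p)$ to the element $g=h\phi(p)h^{-1}$ and the conjugates $Q_i$ of $P_i$ by $hp_0\cdots p_i$. Hence $\Omega_A$ is the union of the classes meeting $\phi(Z)$. This description holds for every connected reductive group, and it shows that $\Omega_A$ is pulled back from the adjoint group. We therefore assume from now on that $G$ is simply connected.

\subsection{Smoothness of the monodromy map}
The following proposition is closely related to the quasi-Hamiltonian structure on spaces of Stokes data \cite{BY} and to the transversality results of \cite{Steinberg, HL}. We give a direct proof, modelled on the Phragm\'en--Lindel\"of indicator.

\begin{prop}\label{p:smooth}
The map $G\times Z\to G$, $(h,p)\mapsto h\phi(p)h^{-1}$, is smooth. Consequently, so is $X_A\to G$.
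\end{prop}

\begin{proof}
It suffices to show that the differential at $(1,p)$ is surjective. Put $g=\phi(p)$ and $g_i=p_0\cdots p_{i-1}$. After right translation by $g^{-1}$, the image of the differential is
\[
(1-\Ad(g))\fg+\sum_{i=0}^\ell\Ad(g_i)\mathfrak p_i.
\]
Suppose $\xi\neq0$ is orthogonal to this space for the Killing form. Then $\Ad(g)\xi=\xi$, and $\xi_i:=\Ad(g_i)^{-1}\xi$ lies in $\fu_i$. Extend $\xi_1,\dots,\xi_\ell$ to a sequence indexed by $\bZ$ through the rule $\xi_{i+\ell}=\Ad(n)\xi_i$. Then $\xi_i$ and $\xi_{i+1}$ are $P_i$-conjugate elements of $\fu_i$ for every $i$. This is clear for $1\leq i<\ell$. For $i=\ell$, it follows from $\Ad(n)\xi=\Ad(p_\ell)^{-1}\xi_\ell$ and $np_0n^{-1}\in P_\ell$.

Let $\kappa$ be the smallest level of a root occurring in some $\xi_i$. Let $F_i(\theta)$ be the maximum of $f_\alpha(\theta)$ over the roots $\alpha$ of level $\kappa$ occurring in $\xi_i$, with $\max\emptyset=-\infty$. For $\theta\in\Theta_i$ and $c<0$, consider the sum of the root spaces satisfying
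\[
\lim_{r\to0}r^\kappa\,\mathrm{Re}\,\alpha(A)(re^{i\theta})\leq c.
\]
This subspace is $P_i$-stable, since the limit lies in $[-\infty,0]$ for every root of $P_i$. For $j\in\{i,i+1\}$, it contains $\xi_j$ exactly when $F_j(\theta)\leq c$. Hence $F_i=F_{i+1}$ on $\Theta_i$.

It follows that every $F_i$ is finite, and that there is a continuous $2\pi$-periodic function $F$ which equals $F_i$ on the closure of $\Theta_{i-1}\cup\Theta_i$. If $\alpha$ occurs in $\xi_i\in\fu_{i-1}\cap\fu_i$, then $f_\alpha$ is negative on both intervals. It is also negative at their common endpoint, because its zeros are simple. Thus $F<0$ everywhere.

Near a point where $F$ attains its maximum, we have $F\geq f_\alpha$ for some $\alpha$ of level $\kappa$, with equality at that point. So $f_\alpha$ has a negative local maximum. This contradicts $f_\alpha''=-\kappa^2f_\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{t:general}(1) and (2)}
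Part (1) follows from Proposition \ref{p:smooth}, since smooth maps are open. For part (2), let $U$ be the unipotent radical of $B$, and consider
\[
\widetilde Z=\{(p,hB)\in Z\times G/B\mid h^{-1}\phi(p)h\in B\}.
\]
Let $\pi:\widetilde Z\to B/U=T$ record the image of $h^{-1}\phi(p)h$. By Proposition \ref{p:smooth}, $\pi$ is smooth of some constant relative dimension $D$. For $s\in T$, let $\widetilde Z_s=\pi^{-1}(s)$, and let $I_s$ be the kernel of
\[
S\to H^*(G/B)\to H^*(\widetilde Z_s).
\]

\begin{lem}
The ideal $I_s$ is independent of $s$ and stable under $W$.
\end{lem}

\begin{proof}
As in Mellit's cell decomposition \cite{Mellit}, we stratify by the position of the invariant flag. The group $B\times B$ acts on $Z$ through the first and last factors, and $\phi$ intertwines this action with left and right multiplication on $G$. Let $w\in W$. Each point of $BwB/B$ is uniquely of the form $bwB$ with $b$ in a certain subgroup of $U$. Conjugating $p$ by $b^{-1}$ identifies the part of $\widetilde Z$ above this cell with
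\[
(BwB/B)\times\phi^{-1}(wBw^{-1}),
\]
and $\pi$ factors through the second factor. Left multiplication by $T$ preserves this factor and covers a simply transitive action of $T$ on the target of $\pi$. So $\pi$ is a trivial fibration on each of these finitely many pieces. By the long exact sequences of the stratification, the sheaves $R^j\pi_!\bC$ are local systems on $T$.

Let $f\in S$ be homogeneous of degree $k$. Cup product with $f$, followed by integration along the fibres, gives a morphism of local systems $R^{2D-2k}\pi_!\bC\to\bC$. By Poincar\'e duality on $\widetilde Z_s$, its stalk at $s$ is zero exactly when $f\in I_s$. As $T$ is connected, this condition does not depend on $s$.

Now choose $s$ with centraliser $T$. Then $\widetilde Z_s=\{(p,hT)\mid\phi(p)=hsh^{-1}\}$, and $hT\mapsto hw^{-1}T$ identifies $\widetilde Z_s$ with $\widetilde Z_{w(s)}$. Hence $wI_s=I_{w(s)}=I_s$.
\end{proof}

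Let $I_A$ be this common ideal. Let $\cC$ be the class of $su$ as in \S\ref{ss:Springer}, with $B_s=B\cap G_s$.

Suppose $\cC\subset\Omega_A$, say $\phi(p)=hsuh^{-1}$. Regard $\fB_{\log u}$ as a subvariety of $G_s/B_s\subseteq G/B$. Then $F\mapsto(p,hF)$ maps $\fB_{\log u}$ into $\widetilde Z_s$, so $I_A$ maps to zero in $H^*(\fB_{\log u})$. By (S2), $E_u\not\subset I_A$, and hence $E_\cC\not\subset I_A$.

Suppose $\cC\not\subset\Omega_A$. Since $\Omega_A$ is open, it does not meet $\overline\cC$. The Jordan decomposition gives $sU\cong B\times^{B_s}s\exp(\fn_s)$. So $(p,hB)\mapsto h^{-1}\phi(p)h$ defines a map to the quotient stack
\[
\widetilde Z_s\longrightarrow sU/B\cong\fn_s/B_s.
\]
This map induces $S\to H^*(\widetilde Z_s)$, and its image avoids $\oO$. By (S3), $E_u\subset I_A$. Since $I_A$ is $W$-stable, $E_\cC\subset I_A$. \qed

\subsection{Counting points}\label{ss:count}
Let $w_i\in W$ be the relative position $w(B_{i-1},B_i)$. The braid attached to $A$ is $\beta_A=\widetilde{w_1}\cdots\widetilde{w_\ell}$. For toral $A$, this is the braid of \cite{BBAMY, KW}. In the finite Hecke algebra with parameter $q$, put
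\[
\tau_A=T_{w_1}\cdots T_{w_\ell}\sum_{v\in W_H}T_v,
\]
where $W_H$ is the Weyl group of $H$. For $E\in\Irr(W)$, let $E_q$ be the corresponding module for the Hecke algebra, and let $\rho_E$ be the corresponding unipotent character of the split group $G(\Fq)$. Let $R_w$ be the Deligne--Lusztig character attached to the trivial character of a torus of type $w$. The multiplicities $\langle\rho_E,R_w\rangle$ are known and independent of $q$, and $\rho_E(1)$ is a known polynomial in $q$ \cite{LBook}. In the notation of \S\ref{ss:Springer}, put
\[
\mathsf m_\cC(E)=\frac1{|W_s|}\sum_{w\in W_s}\frac{\tr(w,E_u)\,\langle\rho_E,R_w\rangle}{\det(q-w\mid\ft)}.
\]
Theorem \ref{t:general}(3) is the case $p=k=1$ of the following result. The use of point counts in this setting is due to Lusztig \cite{LWeyl}; see also \cite{Trinh, KW}.

\begin{thm}\label{t:count}
Let $A_1,\dots,A_p$ be non-zero irregular classes, with $p\geq1$, and let $\cC_1,\dots,\cC_k$ be conjugacy classes. Fix $p+k$ distinct points of $\bP^1$. There is a $G$-connection on their complement with class $A_j$ at the $j$th point, and with regular singularities of monodromies $\cC_1,\dots,\cC_k$ at the remaining points, if and only if
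\[
\Sigma:=\sum_{E\in\Irr(W)}\rho_E(1)^{2-p-k}\prod_{j=1}^p\tr(\tau_{A_j},E_q)\prod_{i=1}^k\mathsf m_{\cC_i}(E)
\]
is non-zero as a rational function of $q^{1/2}$.
\end{thm}

\begin{proof}
For an irregular class $A$, let
\[
Y_A=\{(g,F_0,\dots,F_\ell)\in G\times(G/B)^{\ell+1}\mid w(F_{i-1},F_i)=w_i,\ w(F_\ell,gF_0)\in W_H\}.
\]
Sending $F_i$ to the conjugate of $P_i$ containing it gives a map $Y_A\to X_A$. Since $P_{i-1}$ and $P_i$ share the Levi subgroup $H$, each Borel subgroup $F_{i-1}\subseteq Q_{i-1}$ determines a unique $F_i\subseteq Q_i$ in relative position $w_i$. So $Y_A\to X_A$ is a fibration with fibre $P_0/B$, and $Y_A\to G$ is smooth with image $\Omega_A$.

Let $Y\subset\prod_jY_{A_j}\times G^k$ be the locus where the product of all $p+k$ group elements is $1$. By base change, $Y\to G^k$ is smooth of some constant relative dimension $D$. The required connection exists if and only if the preimage $Y'\subseteq Y$ of $\prod_i\cC_i$ is non-empty.

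Spread these data out over a finitely generated subring of $\bC$, and reduce modulo a general maximal ideal. The resulting characteristic is large. The reduction preserves the smoothness of $Y\to G^k$, the emptiness or non-emptiness of $Y'$, and the pairs $(W_s,E_u)$ attached to the $\cC_i$. Let $\Fq$ run over the finite extensions of the residue field. As in \cite[\S 1.2]{LWeyl}, the number of $\Fq$-points of $Y_A$ above $g$ is a trace on the space of functions on $(G/B)(\Fq)$, and equals $\sum_E\tr(\tau_A,E_q)\rho_E(g)$.

Let $\cC$ be one of the $\cC_i$. Let $Q_w$, for $w\in W_s$, be the Green functions of $G_s$. Define a class function $\chi_\cC$ on $G(\Fq)$, supported on the conjugates of the elements $sv$ with $v\in G_s(\Fq)$ unipotent, by
\[
\chi_\cC(sv)=\frac1{|W_s|}\sum_{w\in W_s}\tr(w,E_u)\,Q_w(v).
\]
By \cite{Springer, Kazhdan}, this is the alternating trace of Frobenius on the multiplicity space of $E_u$ in the cohomology of the Springer fibre of $v$. Hence $\chi_\cC$ is supported on $\overline\cC$, equals $q^{d_\cC}$ on $\cC$, and is $O(q^{d_{\cC'}})$ on each class $\cC'\subset\overline\cC$.

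The Deligne--Lusztig restriction of the unipotent character $\rho_E$ to a torus of type $w$ is the constant function $\langle\rho_E,R_w\rangle$. Evaluating it at $s$ with the character formula \cite[Proposition 12.2]{DM} gives
\[
\frac1{|G_s(\Fq)|}\sum_vQ_w(v)\rho_E(sv)=\frac{\langle\rho_E,R_w\rangle}{\det(q-w\mid\ft)}.
\]
Therefore, $\langle\chi_\cC,\rho_E\rangle=\mathsf m_\cC(E)$. Write $(g_1,\dots,g_k)$ for the image in $G^k$ of a point of $Y$. Frobenius' formula for a convolution of class functions now yields
\begin{equation}\label{eq:count}
\sum_{Y(\Fq)}\ \prod_{i=1}^k\chi_{\cC_i}(g_i)=|G(\Fq)|^{p+k-1}\,\Sigma.
\end{equation}

If $Y'$ is empty, then the open image of $Y$ misses $\prod_i\overline{\cC_i}$. So \eqref{eq:count} vanishes for infinitely many $q$, and $\Sigma=0$. If $Y'$ is non-empty, then it has dimension $D+\sum_i(|\Phi|-2d_{\cC_i})$. Over fields where its components are defined, its contribution to \eqref{eq:count} is asymptotic to a positive multiple of $q^{D+\sum_i(|\Phi|-d_{\cC_i})}$. Any other tuple of classes $\cC_i'\subset\overline{\cC_i}$ contributes $O(q^{D+\sum_i(|\Phi|-d_{\cC_i'})})$, which is of lower order. Thus $\Sigma\neq0$.
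\end{proof}

\section{Isoclinic connections}\label{s:isoclinic}

In \S\S\ref{ss:gradings}--\ref{ss:geometric}, we only assume that $A$ has a single level $\nu$. The groups $P_i$ then depend only on the leading term of $A$, and so does $\Omega_A$. Putting $z=t^{-1}$, we may thus assume that $A\,dt/t=az^\nu\,dz/z$ with $a\in\ft$.

Let $M$ be the centraliser in $G$ of the sum of the positive coroots of $H$. This Levi subgroup contains $n$, because $n$ normalises $B_H$. Moreover, $M\cap H=T$. Hence $A$ is an isoclinic irregular class for $M$. If $A$ is isoclinic for $G$, then $M=G$.

\subsection{Gradings of the loop algebra}\label{ss:gradings}
For a rational point $x\in\ft$ and $r\in\mathbb Q$, let $\fg_{x,r}$ be the sum of the spaces $z^k\fg_\alpha$ with $\alpha(x)+k=r$. Here $\alpha\in\Phi\cup\{0\}$ and $\fg_0=\ft$. We write $\fg_{x,>r}\subset\fg(\!(z)\!)$ and $\fg_{x,<r}\subset\fg(\!(z^{-1})\!)$ for the completed sums. Let $G_{x,0}$ be the connected reductive group with Lie algebra $\fg_{x,0}$, and let $G_{x,\geq0}\subset G(\!(z)\!)$ and $G_{x,\leq0}\subset G(\!(z^{-1})\!)$ be the parahoric subgroups of $x$. The affine Weyl group $\Wa$ acts on $\ft$ so that $\Ad(\dot w)\fg_{x,r}=\fg_{wx,r}$.

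We refer to the connection $d+\varphi\,dz/z$ simply as $\varphi$. If $\varphi_r\in\fg_{x,r}$, then the gauge transformation $z^x$ acts by
\begin{equation}\label{eq:gauge}
\sum_r\varphi_r\longmapsto\sum_rz^r\varphi_r(1)-x.
\end{equation}

Let $\cC$ be the class of $su$. Torsion points are dense in the centre of $G_s$, so some element of finite order has the same centraliser as $s$. By Theorem \ref{t:general}(2), it suffices to treat the case $s=\exp(-2\pi iy)$, where $y$ is a rational point of the closed fundamental alcove. Evaluation at $z=1$ identifies $\fg_{y,0}$ with $\fg_s$, and we regard $\cO$ as an orbit in $\fg_{y,0}$. We then have:
\begin{enumerate}
\item[(R)] A formal connection at $z=0$ is regular singular with monodromy $\cC$ if and only if it is gauge equivalent to an element of $y+\cO+\fg_{y,>0}$. This set is stable under the gauge action of $G_{y,\geq0}$.
\end{enumerate}
Indeed, for $e\in\cO$, the terms of positive degree in $y+e+\cdots$ can be gauged away, since $r+\mathrm{ad}(e)$ is invertible for $r>0$. By \eqref{eq:gauge}, the monodromy of $y+e$ is $s\exp(-2\pi i\,e(1))$. Finally, regular singular connections are classified by their monodromy \cite{BV}.

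Next, we choose a homogeneous model for $A$. Let $e_M+\sum_j\bC v_j$ be the Kostant section of $\fm$. Here $e_M$ is a sum of simple root vectors, and $v_j$ has height $1-d_j$, where the $d_j$ are the degrees of the basic invariants of $\fm$. The element $a$ is $M$-conjugate to a unique point $e_M+\sum_jc_jv_j$. Since $\Ad(n)a=e^{-2\pi i\nu}a$, we have $c_j=0$ unless $\nu d_j\in\bZ$. Put
\[
x_0=\nu\rho_M^\vee,\qquad\psi=e_M+\sum_jc_jz^{\nu d_j}v_j\in\fm_{x_0,\nu},
\]
where $\rho_M^\vee$ is the half-sum of the positive coroots of $M$.

Let $\bI\subset G(\!(z)\!)$ be the standard Iwahori subgroup and $\Fl=G(\!(z)\!)/\bI$. The Lie algebra of the pro-unipotent radical of $\bI$ is $\ip=\fn_y\oplus\fg_{y,>0}$, where $\fn_y$ is the nilradical for the Borel subgroup $B_y=\bI\cap G_{y,0}$. Consider the closed subsets
\[
\Fl_\psi=\{h\bI\mid\Ad(h)^{-1}\psi\in\ip\},\qquad
\Fl_\psi(\oO)=\{h\bI\mid\Ad(h)^{-1}\psi\in(\fn_y\cap\oO)+\fg_{y,>0}\}.
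\]

Enlarge $m$ so that $m\nu\in\bZ$ and $mx_0$, $my$ are cocharacters. Let $\lambda\in\Gm$ act on $G(\!(z)\!)$ by $z\mapsto\lambda^mz$, and on $\fg(\!(z)\!)$ by $\varphi(z)\mapsto\lambda^{-m\nu}\varphi(\lambda^mz)$. If $mx$ is a cocharacter, then $\gamma_x(\lambda):=(\lambda^{mx},\lambda)\in T\times\Gm$ acts on $\fg_{x,r}$ by $\lambda^{m(r-\nu)}$. The group $\Gamma=\gamma_{x_0}(\Gm)$ fixes $\psi$, so it acts on $\Fl_\psi$ and $\Fl_\psi(\oO)$. Its fixed locus in $\Fl$ is the disjoint union of the flag varieties
\[
G_{x_0,0}\,\dot w\bI/\bI\cong G_{x,0}/B_x,\qquad B_x=\bI\cap G_{x,0},
\]
indexed by the points $x=w^{-1}x_0$ of the orbit $\Wa x_0$.

\subsection{A geometric criterion}\label{ss:geometric}
The next result extends the geometric criterion of \cite{JY} to parahoric level and to non-toral classes. Let $\Omega_A^M\subseteq M$ be the analogue of $\Omega_A$ for $M$.

\begin{prop}\label{p:geometric}
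The following are equivalent:
\[
\textup{(a)}\ \ \cC\subset\Omega_A,\qquad\textup{(b)}\ \ \Fl_\psi(\oO)\neq\emptyset,\qquad\textup{(c)}\ \ \overline\cC\cap\Omega_A^M\neq\emptyset.
\]
\end{prop}

\begin{proof}
Assume (a), and choose a connection $\nabla$ of class $A$ and monodromy $\cC$. Its restriction to the formal punctured disk at $z=\infty$ is determined by $a$ and the formal monodromy $h$, which satisfies $\Ad(h)a=e^{-2\pi i\nu}a$ \cite{BV, BY}. The Zariski closure of the group generated by $h$ is the product of a finite group and a connected commutative subgroup of $H$. Hence $h=h_1\exp(-2\pi iR)$, where $h_1$ has finite order, and $R$ commutes with $a$ and $h_1$. Conjugate the triple $(a,h_1,R)$ so that $h_1=\exp(-2\pi ix)$ with $x\in\ft$ rational. By \eqref{eq:gauge}, $\nabla$ is then $G(\!(z^{-1})\!)$-gauge equivalent to an element of
\begin{equation}\label{eq:infinity}
\psi_1+\fg_{x,<\nu},\qquad\text{where $\psi_1\in\fg_{x,\nu}$ and $\psi_1(1)$ is conjugate to $a$.}
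\end{equation}
The gauge action of $G_{x,\leq0}$ preserves this form, up to a change of $\psi_1$.

Every $G$-bundle on $\Gm$ is trivial, and $G(\!(z)\!)=G_{y,\geq0}\,G[z^{\pm1}]$. By (R), we can therefore represent $\nabla$ by a Laurent polynomial $\varphi\in y+\cO+\fg_{y,>0}$. Apply the Birkhoff decomposition
\[
G(\!(z^{-1})\!)=\bigcup_{w\in\Wa}G_{x,\leq0}\,\dot w\,(\bI\cap G[z])
\]
to a gauge transformation taking $\varphi$ into \eqref{eq:infinity}. After acting on $\varphi$ by the third factor and replacing $x$ by $w^{-1}x$, we may assume that $\varphi$ lies in $y+\cO+\fg_{y,>0}$ and also has the form \eqref{eq:infinity}. Then
\[
\psi_1=\lim_{\lambda\to+\infty}\lambda^{-\nu}\Ad(\lambda^x)\big(\varphi(\lambda z)-y\big)\in\oO+\fg_{y,>0}.
\]
So a $G_{y,0}$-conjugate of $\psi_1$ lies in $(\fn_y\cap\oO)+\fg_{y,>0}$. Over an algebraic closure of $\bC(\!(z)\!)$, both $\psi_1$ and $\psi$ are conjugate to $az^\nu$, whose centraliser is connected. Connected linear groups over $\bC(\!(z)\!)$ have trivial $H^1$ \cite{Steinberg}, so $\psi_1$ and $\psi$ are $G(\!(z)\!)$-conjugate. This proves (b).

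Assume (b). The product of $\Gamma$ and the connected centre of $M$ is a torus acting on the ind-projective variety $\Fl_\psi(\oO)$, so it has a fixed point. Its fixed points in $\Fl$ are of the form $l\dot w\bI$ with $l\in M_{x_0,0}$. For such a point of $\Fl_\psi(\oO)$, consider the $M$-connection
\[
\varphi=wy+\Ad(l)^{-1}\psi.
\]
By \eqref{eq:gauge} with $x=x_0$, it has class $A$ at $z=\infty$. The gauge transformation $\dot w^{-1}$ takes it into $y+\oO+\fg_{y,>0}$. By (R), it is regular singular at $z=0$ with monodromy in $\overline\cC$. This proves (c).

Finally, (c) implies (a), because $\Omega_A^M\subseteq\Omega_A$ and $\Omega_A$ is open.
\end{proof}

\subsection{The module $L_\nu$}\label{ss:module}
For the rest of this section, $A$ is isoclinic, so that $M=G$ and $x_0=\nu\rho^\vee$. The rational Cherednik algebra is generated by $W$, the multiplication operators on $S$, and the Dunkl operators
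\[
D_v=\partial_v-\nu\sum_{\alpha>0}\frac{\alpha(v)}{\alpha}(1-r_\alpha),\qquad v\in\ft,
\]
where $r_\alpha$ is the reflection in $\alpha$. The module $S$ has a unique maximal proper submodule $J_\nu$. It is graded, and $L_\nu=S/J_\nu$.

Regard the affine roots $\alpha+k$, with $\alpha\in\Phi$ and $k\in\bZ$, as elements of $S$. For $x\in\Wa x_0$, let $W_x\subset\Wa$ be its stabiliser. Let $\fc_x\subset S$ be the ideal generated by the $W_x$-invariants vanishing at $x$, so that $S/\fc_x$ is a local ring. Let $e_x$ be the product of the factors $b-\nu$, over the negative affine roots $b$ with $b(x)=\nu$. Put
\[
K_x=\{f\in S\mid e_xf\in\fc_x\},\qquad K=\bigcap_{x\in\Wa x_0}K_x.
\]

\begin{prop}\label{p:radical}
The ideal $J_\nu$ is spanned by the top-degree terms of the elements of $K$.
\end{prop}

For elliptic slopes, this is essentially due to Oblomkov and Yun \cite{OY}, who use the Hitchin fibration; see also \cite{VV}. We give an algebraic proof valid for all slopes.

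\begin{proof}
For a simple affine root $b$, put $\partial_b=b^{-1}(1-r_b)$. Call an ideal $N\subseteq S$ \emph{stable} if it is preserved by all the operators $(b-\nu)\partial_b$. A stable ideal satisfies
\begin{equation}\label{eq:stable}
(b-\nu)\,r_bN\subseteq N.
\end{equation}
Since $r_b$ permutes the negative affine roots other than $-b$, we have
\begin{equation}\label{eq:euler}
r_b(e_{r_bx})=
\begin{cases}
(b-\nu)\,e_x&\text{if }b(x)=\nu,\\
e_x/(-b-\nu)&\text{if }b(x)=-\nu,\\
e_x&\text{otherwise.}
\end{cases}
\end{equation}
Let $x_1$ be the point of $\Wa x_0$ in the closed fundamental alcove. Then $e_{x_1}=1$, so $K\neq S$.

\emph{Step 1: $K$ is stable.} Let $f\in K$ and $x\in\Wa x_0$. If $b(x)=0$, then $e_x\partial_bf=\partial_b(e_xf)\in\fc_x$. Suppose $b(x)\neq0$. Applying $r_b$ to $e_{r_bx}f\in\fc_{r_bx}$ and using \eqref{eq:euler}, we get $(b-\nu)e_x\,r_bf\in\fc_x$. As $b$ is invertible modulo $\fc_x$, it follows that $(b-\nu)\partial_bf\in K_x$.

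\emph{Step 2: every stable ideal $N$ vanishing at $x_0$ lies in $K$.} If $N$ vanishes at $x$ and $b(x)<0$, then $N$ vanishes at $r_bx$ by \eqref{eq:stable}. A sequence of such reflections takes $x_0$ to $x_1$, so $N$ vanishes at $x_1$.

The group $W_{x_1}$ is generated by the simple reflections $r_b$ with $b(x_1)=0$. For these, $b-\nu$ is invertible modulo $\fc_{x_1}$, so $\partial_b$ preserves $N+\fc_{x_1}$. Hence all iterates of these $\partial_b$, applied to an element of $N$, vanish at $x_1$. The functionals obtained in this way span the dual of the coinvariant algebra $S/\fc_{x_1}$ \cite{BGG}. Therefore, $N\subseteq\fc_{x_1}=K_{x_1}$.

Now suppose $N\subseteq K_x$ and $b(x)>0$. For $f\in N$, we have $(b-\nu)e_x\,r_bf\in\fc_x$ by \eqref{eq:stable}. By \eqref{eq:euler}, the element $(b-\nu)e_x$ is $r_b(e_{r_bx})$ times a unit of $S/\fc_x$. Thus $N\subseteq K_{r_bx}$. Every point of the orbit is reached from $x_1$ by such reflections, so $N\subseteq K$.

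\emph{Step 3: comparison with the rational algebra.} The trigonometric Cherednik algebra $\mathbb H$ is generated by $S$ and $\Wa$. Writing $\sigma_b$ for the simple reflections, its cross relations are
\[
\sigma_bf-r_b(f)\sigma_b=\nu\,\partial_b(f),\qquad f\in S.
\]
We use Cherednik's embedding of $\mathbb H$ into the completed rational algebra \cite{Cherednik}. Let $\eta$ be the power series $\eta(X)=X^{-1}-(1-e^{-X})^{-1}$. Then $\mathbb H$ acts on $S$ as follows: $W$ acts as usual, translation by $v$ acts by $e^{-D_v}$, and $\xi\in\ft^*$ acts by
\[
\widehat\xi=\xi+\xi(x_0)+\nu\sum_{\alpha>0}\xi(\alpha^\vee)(1-r_\alpha)\,\eta(D_{\alpha^\vee}).
\]
(When the $D_v$ are taken as coordinates, $\xi$ is a transposed rational Dunkl operator. The correction terms turn it into the transposed trigonometric Dunkl--Cherednik operator; cf.\ \cite{Opdam}.)

Define $\iota:S\to S$ by $\iota(f)=f(\widehat\xi)\cdot1$. Since $\widehat\xi-\xi$ does not raise degrees, $\iota$ is a bijection preserving top-degree terms. The image of $1-r_\alpha$ vanishes at $0$, so $\iota(f)(0)=f(x_0)$. Since $\Wa$ fixes $1$, the map $\iota$ intertwines $r_b+\nu\partial_b=1-(b-\nu)\partial_b$ with $\sigma_b$. So $\iota$ takes stable ideals bijectively to $\mathbb H$-submodules.

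The operators $D_v$ are locally nilpotent, and thus can be recovered from their exponentials. Hence the $\mathbb H$-submodules of $S$ are exactly the submodules for the rational algebra. Step 1 now gives $\iota(K)\subseteq J_\nu$. Since $J_\nu$ vanishes at $0$, Step 2 gives $\iota^{-1}(J_\nu)\subseteq K$. So $\iota(K)=J_\nu$, and the proposition follows.
\end{proof}

We now interpret $K$ geometrically, following \cite{OY}. For $f\in S$ of degree $k$, let $\widetilde f$ be the homogeneous polynomial of degree $k$ on $\mathrm{Lie}(T\times\Gm)$ with $\widetilde f(x,1/m)=f(x)$. Its restriction to $\ft$ is the top-degree term of $f$. Since $\Fl=(G(\!(z)\!)\rtimes\Gm)/(\bI\rtimes\Gm)$, the polynomial $\widetilde f$ defines a characteristic class in $H_\Gamma^{2k}(\Fl)$.

\begin{lem}\label{l:fixed}
We have $f\in K$ if and only if $\widetilde f$ restricts to zero in $H^*_\Gamma(\Fl_\psi^\Gamma)$.
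\end{lem}

\begin{proof}
Let $x=w^{-1}x_0$. By Borel's presentation of the cohomology of a flag variety, $\widetilde f$ vanishes on the fixed component $G_{x,0}/B_x$ exactly when $f\in\fc_x$. Put $V=\fg_{x,\nu}$ and $V^+=V\cap\ip$. The intersection $\Hess_x$ of this component with $\Fl_\psi$ is the fibre of the projective morphism
\[
G_{x,0}\times^{B_x}V^+\longrightarrow V
\]
above the regular semisimple element $\Ad(\dot w)^{-1}\psi$.

This morphism is smooth over the regular semisimple locus. To see this, let $\psi'\in V^+$ be regular semisimple, and let $\xi\in\fg_{x,-\nu}=V^*$ annihilate $[\fg_{x,0},\psi']+V^+$. Then $\xi$ commutes with $\psi'$, so it is semisimple. Moreover, $\xi\in\fg[z]$. A homogeneous invariant of degree $j>0$ takes on $\xi$ a value which is both a polynomial in $z$ and a multiple of $z^{-j\nu}$. So $\xi$ is also nilpotent, and $\xi=0$.

Thus $\Hess_x$ is the transverse zero locus of a section of the bundle with fibre $V/V^+$, whose Euler class is $\pm\widetilde{e_x}$. It remains to show that a class $c\in H^*(G_{x,0}/B_x)$ vanishes on $\Hess_x$ if and only if $c\cup[\Hess_x]=0$. One direction is clear. For the other, note that $G_{x,0}\times^{B_x}V^+$ retracts onto $G_{x,0}/B_x$. By Deligne's theorem on invariant cycles, the image of $H^*(G_{x,0}/B_x)$ in $H^*(\Hess_x)$ is the space of monodromy invariants. By semisimplicity of the monodromy, the Poincar\'e pairing is non-degenerate on this space \cite[4.1.1, 4.2.6]{Deligne}. If $c\cup[\Hess_x]=0$, then $c|_{\Hess_x}$ is orthogonal to the whole image, and so it vanishes.
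\end{proof}

\subsection{Proof of Theorem \ref{t:isoclinic}}
Suppose $\cC\not\subset\Omega_A$. By Proposition \ref{p:geometric}, the map of stacks
\[
\Gamma\backslash\Fl_\psi\longrightarrow\fn_y/(B_y\times\gamma_y(\Gm)),\qquad h\bI\longmapsto\Ad(h)^{-1}\psi\bmod\fg_{y,>0},
\]
avoids $\oO$. Note that $\gamma_y(\Gm)$ acts on $\fn_y$ by scaling. Let $f_0\neq0$ be a homogeneous element of the $E_u$-isotypic component of $S$. By (S3), $f_0$ is the top-degree term of some $f$ such that $\widetilde f$ vanishes on $\Fl_\psi$. By Lemma \ref{l:fixed} and Proposition \ref{p:radical}, $f_0\in J_\nu$. Thus $E_u$ does not occur in the restriction of $L_\nu$ to $W_s$. In particular, $E_\cC$ does not occur in $L_\nu$.

Suppose $\cC\subset\Omega_A$. Then $\Fl_\psi(\oO)$ is non-empty, so it has a $\Gamma$-fixed point $h\bI$. Let $e\in\oO$ be the image of $\Ad(h)^{-1}\psi$ in $\fn_y$. The intersection of $\Fl_\psi$ with $hG_{y,\geq0}/\bI$ is a $\Gamma$-stable copy of the Springer fibre $\fB_e$. Springer fibres have no odd cohomology \cite{DLP}, so $H^*_\Gamma(\fB_e)$ injects into $H^*_\Gamma(\fB_e^\Gamma)$. By Lemma \ref{l:fixed}, $\widetilde f$ vanishes in $H^*_\Gamma(\fB_e)$ for every $f\in K$. Passing to ordinary cohomology and using Proposition \ref{p:radical}, we find that $J_\nu$ maps to zero in $H^*(\fB_e)$. By (S2), $E_u\not\subset J_\nu$. Hence the irreducible module $E_\cC$ injects into $L_\nu$. \qed

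\subsection{Applying the criterion}
The proof shows that $\cC\subset\Omega_A$ if and only if $E_\cC\not\subset J_\nu$. This can be tested on a single polynomial. Identify $\ft$ with $\ft^*$ by the Killing form. Then $J_\nu$ is the radical of the $W$-invariant form $(f,f')\mapsto(f(D)f')(0)$ \cite{DJO}. Since $E_\cC$ occurs only once in its degree, for any non-zero real polynomial $f\in E_\cC$ we obtain
\[
\cC\subset\Omega_A\iff f(D)f\neq0.
\]
If $\cC$ is semisimple, one can take for $f$ the product of the positive roots of $G_s$.

If the stratum of $\cC$ contains a unipotent class $\cC'$, then the condition is simply $\cC'\geq\cC_\nu$, and it can be read from the tables in \cite{JY, KW}. By \cite[\S 1.5]{LStrata}, this covers all classes in types $A$ and $E_6$. In types $G_2$, $F_4$, $E_7$, $E_8$ there are respectively $1$, $4$, $1$, $5$ further strata. The criterion above decides these too, although we do not tabulate the answers.

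\section{Minimal unipotent classes}\label{s:nice}

\subsection{Proof of Theorem \ref{t:nice}(1)}
Let $A$ have one level $\nu$, and let $M$ be as in \S\ref{s:isoclinic}. Apply \cite[Theorem 1]{KW} to each simple factor of the adjoint group of $M$. This gives a unipotent class $\cC_\nu^M\subset M$ such that the unipotent classes in $\Omega_A^M$ are those whose closure contains $\cC_\nu^M$. By Proposition \ref{p:geometric} with $y=0$, a unipotent class $\cC\subset G$ lies in $\Omega_A$ if and only if $\overline\cC\supseteq\cC_\nu^M$. We may therefore take for $\cC_A$ the class of $G$ containing $\cC_\nu^M$. \qed

\subsection{A toral class with two levels}
Let $G=\SL_{2N}$ with $N\geq3$, and let $\zeta=e^{\pi i/N}$. Consider
\[
A=\mathrm{diag}(q_j)_{j\in\bZ/2N},\qquad q_j=(-1)^jt^{-1/2}+\zeta^jt^{-1/(2N)}.
\]
The $q_j$ are distinct, and continuation around $0$ takes $q_j$ to $q_{j-1}$. So $A$ is a toral irregular class, with levels $1/2$ and $1/(2N)$. This example was suggested by the braid of type $F_4$ with two minimal classes in \cite[\S 2.4]{KW}, which is supported on a subdiagram of type $C_3$.

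\begin{prop}\label{p:example}
An element $g\in\SL_{2N}$ lies in $\Omega_A$ if and only if $\dim\ker p(g)\leq N+1$ for every polynomial $p$ of degree two.
\end{prop}

\begin{proof}
We may work in $\GL_{2N}$. We first compute the braid. Away from the Stokes directions, the $q_j$ with $j$ even and those with $j$ odd form two blocks of size $N$ in the dominance order. At $\theta\in\pi+2\pi\bZ$, the order changes by the permutation $\sigma$ which exchanges the blocks and preserves the order within each.

Within a block, the order is that of the real parts of the vertices of a rotating regular $N$-gon. It changes at $\theta\in2\pi\bZ$, when both polygons are symmetric about the real axis. The polygons differ by a rotation through $\pi/N$. So one block is permuted by $(1\,2)(3\,4)\cdots$ and the other by $(2\,3)(4\,5)\cdots$. Call these permutations $c_1$ and $c_2$, in a suitable order. Then $\beta_A$ is the product of the lifts of $(c_1,c_2)\in S_N\times S_N$ and $\sigma$. Moving $c_2$ past $\sigma$ and shifting $c_1$ cyclically, we obtain the lift of $\sigma\cdot(c,1)$, where $c=c_2c_1$ is a Coxeter element of $S_N$.

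Hence $\Omega_A$ consists of the classes meeting $B\sigma(c,1)B$. Let $B_N\subset\GL_N$ be the upper triangular subgroup. Conjugating by block upper triangular matrices, we see that these are the classes of the matrices
\[
\begin{pmatrix}0&X\\1&Y\end{pmatrix},\qquad X\in B_NcB_N,\quad Y\text{ arbitrary}.
\]
The conjugates of elements of $B_NcB_N$ are exactly the regular elements of $\GL_N$ \cite{Steinberg}, that is, those with one-dimensional eigenspaces. So $g\in\Omega_A$ if and only if there is an $N$-dimensional subspace $V\subset\bC^{2N}$ such that:
\begin{enumerate}
\item[(i)] $V\cap gV=0$;
\item[(ii)] the endomorphism $X$ of $V$ defined by $g^2v\equiv Xv\bmod gV$ is regular.
\end{enumerate}
For $\lambda\in\bC$, put $g_\lambda=g+\lambda g^{-1}$. A vector $v\in V$ satisfies $Xv=-\lambda v$ exactly when $g_\lambda v\in V$. Note also that the non-zero spaces $\ker p(g)$, with $p$ of degree two, are precisely the eigenspaces of the operators $g_\lambda$.

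Suppose that $V$ exists. An eigenspace of $g_\lambda$ meets $V$ inside $\ker(X+\lambda)$, and hence in dimension at most one. So it has dimension at most $N+1$.

Conversely, suppose that all eigenspaces of all $g_\lambda$ have dimension at most $N+1$. Then $g$ is not scalar, so each eigenspace of $g$ is properly contained in some $\ker p(g)$, and has dimension at most $N$. We show that (i) and (ii) hold for a general $V$ in the Grassmannian, which has dimension $N^2$. The subspaces $V$ containing a given $j$-dimensional space form a family of dimension $N(N-j)$, which is empty if $j>N$.

If (i) fails, then $V$ contains $v$ and $gv$ for some $v\neq0$. According to whether $v$ is an eigenvector or not, such $V$ form a family of dimension at most $(N-1)+N(N-1)$ or $(2N-1)+N(N-2)$. Both numbers equal $N^2-1$.

If (i) holds and (ii) fails, then $V\supseteq\Pi+g_\lambda\Pi$ for some $\lambda$ and some plane $\Pi$. Let $j=\dim(\Pi+g_\lambda\Pi)$. For fixed $\lambda$ and $j$, these planes form a family of dimension at most $jN-2$:
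\begin{itemize}
\item If $j=4$, this holds because the variety of all planes has dimension $4N-4$.
\item If $j=3$, then $g_\lambda v\in\Pi$ for some non-zero $v\in\Pi$. So either $\Pi=\langle v,g_\lambda v\rangle$ or $\Pi$ contains an eigenline. These cases give at most $2N-1$ and $N+(2N-2)$ parameters.
\item If $j=2$, then either $\Pi$ lies in an eigenspace, or $\Pi=\langle v,g_\lambda v\rangle$ for a general $v\in\Pi$. Each case gives at most $2N-2$ parameters.
\end{itemize}
Letting $\lambda$ vary, the corresponding subspaces $V$ form a family of dimension at most
\[
1+(jN-2)+N(N-j)=N^2-1.
\]
Thus a general $V$ satisfies both conditions.
\end{proof}

\subsection{Proof of Theorem \ref{t:nice}(2)}
Label a unipotent class of $\SL_{2N}$ by the transpose $\mu$ of its Jordan type. The closure order is then opposite to the dominance order on $\mu$. By Proposition \ref{p:example}, the class lies in $\Omega_A$ if and only if $\mu_1+\mu_2\leq N+1$. For $1\leq j\leq(N+1)/2$, this inequality holds for the partition
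\[
\mu^{(j)}=(N+1-j,\,j,\,j,\dots,j,\,r),\qquad0\leq r<j,
\]
of $2N$. If $\mu$ satisfies the inequality, then $j=\mu_2$ lies in the above range, and $\mu^{(j)}$ dominates $\mu$. The first part of $\mu^{(j)}$ decreases strictly with $j$. Since $j\leq N-1$, the sum of its first three parts is $N+1+j$, which increases strictly with $j$. So the $\mu^{(j)}$ are pairwise incomparable, and they label exactly the minimal unipotent classes in $\Omega_A$. \qed

In the smallest case, $G=\SL_6$ and $A$ has the conjugates of $t^{-1/2}+t^{-1/6}$ as its eigenvalues. The Jordan types $(4,1,1)$ and $(3,3)$ both occur as monodromies, while $(3,2,1)$ does not.

\end{document}
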